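\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\bif}{\mathrm{bif}}
\newcommand{\tr}{\mathrm{tr}}

\title{Sequences of multiplier maps\\ and higher bifurcation currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $(f_\lambda)$ be an algebraic family of rational maps of the Riemann sphere. We prove that the parameters for which $p$ cycles have prescribed multipliers are equidistributed with respect to the $p$-th power of the bifurcation current. The codimension $p$ is arbitrary, the periods tend to infinity independently, and the multipliers need not be generic. In particular, rational maps of degree $d$ with $2d-2$ cycles of any given multipliers equidistribute towards the bifurcation measure.

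We prove the same result for $p$ relations in the orbits of critical or marked points. The proof constructs inverse branches and uses no arithmetic.
\end{abstract}

\section{Introduction}

This work starts from a problem on parameter spaces. Let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of rational maps of degree $d\geq 2$. Fix complex numbers $w_1,\dots,w_p$ and consider the parameters for which $f_\lambda$ has $p$ cycles of periods $n_1,\dots,n_p$ and multipliers $w_1,\dots,w_p$. One expects these subvarieties, suitably normalized, to tend to the power $T_\bif^p$ of the bifurcation current as the periods grow. The same is expected when a cycle is replaced by a relation in the orbit of a critical point, and $T_\bif$ by the activity current of that point. This is the equidistribution problem in higher codimension, discussed in Dujardin's survey \cite{Du}.

It is a question about preimages. Our subvarieties are the fibres of the multivalued maps $F_\bn:\Lambda\to\C^p$ which send $\lambda$ to the multipliers of its cycles. For general sequences of this kind, value distribution theory gives equidistribution outside a pluripolar set of values \cite{RS,DS}. Dinh \cite{Di} showed that, when the postcritical currents converge, the exceptional set lies in a countable union of analytic sets. Here the question is whether it is empty.

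In codimension one much is known. Levin \cite{Le} treated the centres in the quadratic family, Dujardin--Favre \cite{DF} the relations of one critical point, and Okuyama \cite{O1} the multiplier $0$. Bassanelli--Berteloot \cite{BB} treated attracting multipliers, and Buff--Gauthier \cite{BG} and Gauthier \cite{Ga} all multipliers in the space of polynomials. These proofs use the compactness of plurisubharmonic functions, which does not control wedge products.

In higher codimension, convergence after averaging over the multipliers is proved in \cite{BB} for rapidly increasing periods. Gauthier--Okuyama--Vigny \cite{GOV} removed the condition on the periods. They deduced convergence for multipliers outside a pluripolar set, along suitable sequences, and treated attracting multipliers in maximal codimension. In maximal codimension and for algebraic data there is also an approach through points of small height, due to Favre--Gauthier \cite{FG} and Yuan--Zhang \cite{YZ}. As far as we know, the problem was open for arbitrary multipliers, and for critical relations in intermediate codimension.

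\medskip

We solve both problems in Theorem \ref{main}, for every algebraic family, in every codimension, and with no relation between the periods. The two kinds of conditions may be mixed. In families with degenerate critical points the multiplier $0$ is treated as a critical relation. We obtain no rate of convergence.

We impose the conditions one at a time, by increasing length. The first $p-1$ of them cut out a curve. In the space of orbits their equations have small degree, so the genus of this curve is small. On it we construct inverse branches, following Lyubich \cite{Ly}, Briend--Duval \cite{BD} and Dinh \cite{Di}. An equation $f^n(a)=b$ means that $f^{n-j}(a)$ is one of the $d^j$ preimages of $b$. As in Nevanlinna's defect relation, only few of these targets can lose their branches.

For multipliers, we show that near most parameters with a periodic critical point the return map is close to a unicritical polynomial. The rescaling is in the spirit of McMullen \cite{Mc}. Each such window contains the same number of solutions for every multiplier in a given bounded set. Finally, an upper bound, close to estimates in \cite{O2,GOV,GV}, shows that almost all the solutions have been found.

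\section{Some definitions}

We write $\omega$ for the Fubini--Study form of mass $1$ on $\P^1$ and $\dist\leq1$ for the chordal distance. We normalize $\ddc$ by $\omega=\ddc\log\sqrt{1+|z|^2}$. Constants $C$ depend only on the family, the marked points and $p$.

\medskip\noindent{\bf 2.1. Families and bifurcation currents}\medskip

Let $\Lambda$ be a smooth irreducible quasi-projective variety of dimension $k$. A \emph{family} is a morphism $\lambda\mapsto f_\lambda$ from $\Lambda$ to the space $\Rat_d$ of rational maps of degree $d\geq2$. A \emph{marked point} is a morphism $a:\Lambda\to\P^1$. We put $x_q:=f_\lambda^q(a(\lambda))$.

Call $\Lambda$ \emph{adapted} if $\Lambda=\overline\Lambda\cap\C^{k'}$ with $\overline\Lambda$ smooth in $\P^{k'}$, if $f_\lambda$ has a homogeneous lift $F_\lambda$ with regular coefficients, and if the marked points have regular lifts to $\C^2\setminus\{0\}$. Every parameter has an adapted Zariski neighbourhood. Put $h:=1+\log\sqrt{1+\|\lambda\|^2}$ and $\Omega:=\ddc h$. The Nullstellensatz gives
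\begin{equation}\label{lift}
\big|\log\|F_\lambda(Z)\|-d\log\|Z\|\big|\leq Ch .
\end{equation}
Hence $G_\lambda:=\lim d^{-q}\log\|F_\lambda^q\|$ is continuous and $|G_\lambda-\log\|\cdot\||\leq Ch$. If $\tilde a$ lifts $a$, the \emph{activity current} of $a$ is $T_a:=\ddc G_\lambda(\tilde a)$. It has a potential which is $O(h)$, and uniformly in $q$
\begin{equation}\label{act}
x_q^*\omega=d^qT_a+\ddc O(h).
\end{equation}
The point $a$ is \emph{active} if $T_a\neq0$. We have $T_{f(a)}=dT_a$, so an active point is not preperiodic for all $\lambda$. Products of currents with continuous potentials charge no proper subvariety.

Let $\mu_\lambda$ be the equilibrium measure of $f_\lambda$. It is continuous in $\lambda$, has no atoms, and satisfies $f_\lambda^*\mu_\lambda=d\mu_\lambda$. By \cite{Ly,FLM},
\begin{equation}\label{lyu}
d^{-j}(f_\lambda^j)^*\delta_y\to\mu_\lambda\quad\text{if $y$ is not an exceptional point of }f_\lambda .
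\end{equation}
A point is \emph{postcritical} if it equals $f_\lambda^q(c)$ with $c$ critical and $q\geq1$. Exceptional points are periodic and postcritical.

On a finite \'etale cover of a Zariski open set, the critical points become disjoint marked points $c$ of constant local degree $e(c)$. We then say that \emph{the critical points are marked}. The \emph{bifurcation current} is
$$T_\bif=\sum_c(e(c)-1)T_c .$$
By DeMarco's formula \cite{De}, it is the $\ddc$ of the Lyapunov exponent.

A parameter is \emph{very general} if it lies outside a suitable countable union of proper subvarieties. At such a parameter, the only relations between the orbits of the critical and marked points are those which hold identically. For an active critical point $c$, let $E(c)$ be the product of the local degrees along its forward orbit at a very general parameter. This number is finite.

\medskip\noindent{\bf 2.2. Sequences of conditions}\medskip

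We consider three kinds of \emph{conditions of length $n$}, with $n\to\infty$. The data $m$ and $w$ may vary with $n$.
\begin{itemize}
\item[(C1)] $f_\lambda^n(a)=b$, where $a,b$ are marked points and $b(\lambda)$ is not exceptional for general $\lambda$.
\item[(C2)] $f_\lambda^n(a)=f_\lambda^m(a)$, where $m\geq0$ and $n-m\to\infty$.
\item[(C3)] $f_\lambda^n(z)=z$ and $(f_\lambda^n)'(z)=w$, where $z\in\P^1$ is a new unknown and $w\in\C$ stays bounded. We require $w\neq0$, unless $E(c)=2$ for every active critical point $c$.
\end{itemize}
The last restriction is void for the family of all rational maps and for that of all polynomials. In any family, periodic critical points are covered by (C2) with $m=0$. Relations with $n-m$ constant reduce to (C1), with $b$ a non-exceptional periodic point marked on a cover.

The \emph{current of the condition} is $T_a$ for (C1) and (C2), and $T_\bif$ for (C3). The \emph{elementary} conditions are (C1) with $b$ not postcritical for very general $\lambda$, (C2) with $m\to\infty$, and (C3).

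Take $p\leq k$ conditions of lengths $\bn=(n_1,\dots,n_p)$ and put $|\bn|:=\sum n_i$. Let $I$ be the set of indices of type (C3). The equations define a subscheme of $\Lambda\times(\P^1)^I$ whose projection to $\Lambda$ is finite and whose components have dimension at least $k-p$. Add up the components of dimension $k-p$ with their multiplicities, push the sum forward to $\Lambda$, and divide by $\prod_{i\in I}n_i$. We denote the resulting current by $Z_\bn$. We define $Z_\bn^\tr\leq Z_\bn$ in the same way, keeping only the components along which the equations are generically transverse.

When the $p$ hypersurfaces meet properly, $Z_\bn$ is their intersection product. In general there are components of larger dimension, for instance when a condition is repeated. They are discarded.

\section{Exceptional set}

Our main result says that these sequences have no exceptional values.

\begin{theorem}\label{main}
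Consider an algebraic family of rational maps over $\Lambda$, and $p\leq\dim\Lambda$ conditions with currents $T_1,\dots,T_p$. When $\min n_i\to\infty$,
$$d^{-|\bn|}Z_\bn\longrightarrow T_1\wedge\dots\wedge T_p$$
weakly on $\Lambda$. If $p=\dim\Lambda$, the total masses converge too. If the conditions are elementary, the same holds for $Z_\bn^\tr$.
\end{theorem}

Apply this to $\Rat_d$, and to local slices of the action of $\mathrm{PGL}_2$.

\begin{corollary}
Let $1\leq p\leq 2d-2$ and let $w\in\C^p$ be arbitrary. The varieties $Z_\bn$ of rational maps of degree $d$ with cycles of periods $n_i$ and multipliers $w_i$, divided by $d^{|\bn|}$, tend to $T_\bif^p$. For $p=2d-2$, the isolated conjugacy classes of such maps equidistribute in the moduli space towards the bifurcation measure.
\end{corollary}

The theorem rests on an upper bound, a genus estimate, and a lower bound on curves.

\begin{proposition}\label{upper}
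If $k=p$, then
$$\limsup d^{-|\bn|}\|Z_\bn\|\leq\int_\Lambda T_1\wedge\dots\wedge T_p<\infty .$$
\end{proposition}

Let $\Lambda$ be adapted. A \emph{curve} is a compact Riemann surface $\Cc$, possibly disconnected, with a holomorphic map $\lambda:\Cc\to\overline\Lambda$ which sends no component to a point or into $\overline\Lambda\setminus\Lambda$. We write $\deg\Cc:=\int\lambda^*\Omega$, and $g(\Cc)$ for the sum of the genera of the components.

\begin{proposition}\label{genus}
Let $k=p$ and let $\Lambda$ be adapted. Let $\Cc$ be the compact normalization of the union of the generically transverse components of the scheme defined by $p-1$ conditions. There is a finite set $\Sigma\subset\Cc$, containing the points at infinity, such that these equations are transverse at every point of $\Cc\setminus\Sigma$ and
$$g(\Cc)+\#\Sigma\leq C(1+n_1+\dots+n_{p-1})\deg\Cc .$$
\end{proposition}

Next consider curves $\Cc_n$, finite sets $\Sigma_n\subset\Cc_n$ containing the points at infinity, and numbers $N_n>0$, such that
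\begin{itemize}
\item[(H1)] $\deg\Cc_n=O(N_n)$, and $N_n^{-1}\lambda_*[\Cc_n]$ tends to a current $S$ on $\Lambda$;
\item[(H2)] $g(\Cc_n)+\#\Sigma_n=o(d^nN_n)$.
\end{itemize}

\begin{proposition}\label{lower}
Assume (H1), (H2), and that the critical points are marked. Take an elementary condition of length $n$ and current $T$. Let $\sigma_n$ be the image in $\Lambda$ of the measure which counts its transverse solutions over $\Cc_n\setminus\Sigma_n$, divided by $n$ in case (C3). Then for every continuous $\chi\geq0$ with compact support,
$$\liminf\,(d^nN_n)^{-1}\langle\sigma_n,\chi\rangle\geq\langle S\wedge T,\chi\rangle .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We argue by induction on $p$, and also prove that $\deg Z_\bn=O(d^{|\bn|})$ when $\Lambda$ is adapted. The case $p=0$ is trivial. We may extract subsequences freely.

\emph{The case $k=p$, elementary conditions.} Put $\mu:=T_1\wedge\dots\wedge T_p$. By Proposition \ref{upper}, it suffices to show that every limit value of $d^{-|\bn|}Z^\tr_\bn$ is at least $\mu$. Since $\mu$ charges no proper subvariety, we may pass to a finite \'etale cover of a Zariski open set. So assume that $\Lambda$ is adapted, that the critical points are marked, and that $n_1\leq\dots\leq n_p=:n$.

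Let $\Cc$ and $\Sigma$ be given by Proposition \ref{genus} for the first $p-1$ conditions, and put
$$N:=d^{n_1+\dots+n_{p-1}}\prod_{i\in I,\ i<p}n_i .$$
The induction hypothesis gives (H1) with $S=T_1\wedge\dots\wedge T_{p-1}$. We have $g(\Cc)+\#\Sigma=O(nN)$, so (H2) holds. Distinct transverse solutions of the last condition over $\Cc\setminus\Sigma$ are distinct transverse solutions of the whole system. Proposition \ref{lower} gives the claim.

\emph{The case $k=p$, arbitrary conditions.} Again we only need a lower bound, now for $Z_\bn$, and we may assume that no $T_i$ vanishes. In (C2) we may assume that $m\to\infty$ or that $m$ is constant. In the second case we have (C1) with $b=x_m$, which is not exceptional for general $\lambda$ because $a$ is active.

Consider (C1) at a very general parameter. The number of postcritical points in $f^{-j}(b)$ is bounded independently of $j$. Indeed, a critical orbit which meets $b$ twice is finite. By \eqref{lyu}, each point $\beta\in f^{-j}(b)$ has multiplicity $e_\beta=o(d^j)$, uniformly in $\beta$. So, given $\epsilon>0$, there is $j$ such that $\sum e_\beta\geq(1-\epsilon)d^j$, where the sum is over the points which are not postcritical.

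On a cover as above, the $\beta$ are disjoint marked points. The divisor $\{x_n=b\}$ is then the sum of the disjoint divisors $e_\beta\{x_{n-j}=\beta\}$. By the elementary case, every limit value of $d^{-|\bn|}Z_\bn$ is at least $(1-\epsilon)^p\mu$.

\emph{The case $k>p$.} Assume that $\Lambda$ is adapted. Let $\tau:\C^{k'}\to\C^{k-p}$ be a very general linear map. It is finite on the components of all the $Z_\bn$. For almost every $t$, the fibre $\Lambda_t$ of $\tau|_\Lambda$ is smooth of pure dimension $p$, and each of its components contains very general parameters. The conditions restricted to $\Lambda_t$ are therefore of the same kind. The measures they define are the slices of $Z_\bn$ and $Z_\bn^\tr$.

These slices have mass at most $\deg Z_\bn$, with equality for $Z_\bn$. Proposition \ref{upper}, applied on one fibre, gives $\deg Z_\bn=O(d^{|\bn|})$. The case $k=p$ and dominated convergence now give the result on test forms $\chi\,\tau^*(\mathrm{vol})$. Such forms, for finitely many $\tau$, span all test forms.
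\end{proof}

The rest of this section proves Propositions \ref{upper} and \ref{genus}. We begin with a classical comparison principle.

\begin{lemma}\label{mass}
Let $V$ be an adapted $\Lambda$, or the part of a curve lying over it, and let $q=\dim V$. Let $\alpha_i,\beta_i$ be positive closed $(1,1)$-currents on $V$ with continuous local potentials. If $\alpha_i=\beta_i+\ddc\psi_i$ with $\psi_i\leq\epsilon h+\mathrm{const}$ and $\epsilon>0$, then
$$\int_V\alpha_1\wedge\dots\wedge\alpha_q\leq\int_V(\beta_1+2\epsilon\Omega)\wedge\dots\wedge(\beta_q+2\epsilon\Omega).$$
\end{lemma}

\begin{proof}
The current $\beta_i+\ddc\max(\psi_i+A,2\epsilon h)$ is positive, and equals $\beta_i+2\epsilon\Omega$ outside a compact set. For $A$ large it equals $\alpha_i$ on any given compact set. Apply Stokes' formula.
\end{proof}

Taking $\beta_i=0$, we see that all products of activity currents and of $\Omega$ have finite mass. By \eqref{lift}, we also get the standard height inequalities for a meromorphic function $z$ on a curve $\Cc$:
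\begin{equation}\label{height}
|\deg f_\lambda(z)-d\deg z|\leq C\deg\Cc,\qquad \deg x_q\leq Cd^q\deg\Cc .
\end{equation}

Write $\rho(z):=(f^n)'(z)$ for a fixed point $z$ of $f^n$. Summing over these points with multiplicity, define the continuous plurisubharmonic function
$$L_n:=\frac1n\sum_z\log\sqrt{1+|\rho(z)|^2}.$$
Sharper forms of the next lemma are in \cite{O2,GOV}.

\begin{lemma}\label{pot}
If $\Lambda$ is adapted and the critical points are marked, then $\ddc L_n=d^nT_\bif+\ddc\psi$ with $\psi\leq Cn^2h+d^n+1$.
\end{lemma}

\begin{proof}
We work on $\Rat_d$ and repeat the critical points according to multiplicity. Let $H(f):=1+|\log(\|F\|^{2d}/|\mathrm{Res}\,F|)|$, so that $H(f_\lambda)\leq Ch$. The spherical derivative satisfies
\begin{equation}\label{sph}
\Big|\log f^\#(z)-\sum_c\log\dist(z,c)\Big|\leq CH,
\end{equation}
and the first two derivatives of $f^n$ are at most $e^{CnH}$. Outside the hypersurface where $f^n$ fixes a critical point, put
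$$\psi_n:=L_n-\frac1n\sum_z\log|\rho(z)|+\sum_c\log\dist(f^n(c),c).$$
There we have
\begin{equation}\label{ddc}
\ddc\psi_n=\ddc L_n-\sum_c\big((f^n(c))^*\omega+c^*\omega\big).
\end{equation}

Let $\mathcal A$ be the set of attracting fixed points of $f^n$. It is permuted by $f$, and $\#\mathcal A\leq(2d-2)n$ by Fatou's theorem. The sum of the first two terms of $\psi_n$ is therefore at most
$$d^n+1-\sum_{z\in\mathcal A}\log f^\#(z)\leq d^n+1+CnH-\sum_c\sum_{z\in\mathcal A}\log\dist(z,c).$$
On a disc of radius $e^{-CnH}$ around $c$, the map $f^n$ is $\frac12$-Lipschitz. So this disc contains at most one fixed point $z$, and for that point
$$\tfrac12\dist(z,c)\leq\dist(f^n(c),c)\leq2\,\dist(z,c).$$
It follows that $\psi_n\leq Cn^2H+d^n+1$.

We also have $\frac1n\sum_z\log|\rho(z)|=\sum_z\log f^\#(z)$. With \eqref{sph} and the last display, this shows that $\psi_n$ is locally bounded below near the hypersurface. The right side of \eqref{ddc} is a difference of currents with continuous potentials, and bounded pluriharmonic functions extend across hypersurfaces. So $\psi_n$ extends continuously, and \eqref{ddc} holds on all of $\Rat_d$. Restrict to $\Lambda$ and use \eqref{act}.
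\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Perturb the equations. In (C1) and (C2), replace $x_n$ by $\gamma(x_n)$ with $\gamma\in\mathrm{PGL}_2(\C)$. In (C3), let $w$ vary. Isolated solutions persist with their multiplicities. So $\|Z_\bn\|$ is at most the corresponding number $M_\bn$ for general values of the perturbation.

These families of equations have no base points. For general values, the solutions are thus finite in number and avoid any given proper subvariety of $\Lambda$. So we may assume that $\Lambda$ is adapted and that the critical points are marked.

Average over $w\in\P^1$ and over $\gamma$ in the Zariski dense subgroup $\mathrm{PSU}(2)$. We get $M_\bn=\int\alpha_1\wedge\dots\wedge\alpha_p$, where in the three cases $\alpha_i$ is
$$x_n^*\omega+b^*\omega,\qquad x_n^*\omega+x_m^*\omega,\qquad \ddc L_n .$$
Fix $\epsilon>0$. By \eqref{act} and Lemma \ref{pot}, for large lengths $d^{-n_i}\alpha_i=T_i+\ddc\psi_i$ with $\psi_i\leq\epsilon h+\mathrm{const}$. Apply Lemma \ref{mass} and let $\epsilon\to0$.
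\end{proof}

\begin{proof}[Proof of Proposition \ref{genus}]
We may treat each component of $\Cc$ separately. For a condition of length $n$, introduce unknowns $z_0,\dots,z_n\in\P^1$ and the equations $z_{q+1}=f_\lambda(z_q)$. According to the case, add the two equations
$$z_0=a,\ z_n=b;\qquad z_0=a,\ z_n=z_m;\qquad z_n=z_0,\ \prod_{q<n}f_\lambda'(z_q)=w.$$
In the last one we clear denominators, using an affine coordinate in which no $z_q$ is identically $\infty$ on $\Cc$. Where $\lambda\in\Lambda$ and all $z_q$ are finite, the new system is equivalent to the old one.

By \eqref{height}, $\deg z_q\leq d^{-1}\deg z_{q+1}+C\deg\Cc$ on $\Cc$. The orbit ends either at $b$ or in a cycle. Hence $\deg z_q\leq C\deg\Cc$ for all $q$.

Let $M$ be the total number of new unknowns and $Y:=\overline\Lambda\times(\P^1)^M$. We have $\dim Y-1$ equations, each a section of a line bundle on $Y$. Let $\mathcal L$ be the tensor product of these bundles and of $K_Y$. It has bounded degree in each $z_q$ and degree $O(M+1)$ in $\lambda$. So its degree on $\Cc$ is at most $C(M+1)\deg\Cc$.

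The exterior product of the differentials of the equations is a section of $T_Y\otimes\mathcal L$ along the solution set. It is not identically zero on $\Cc$. Locally it is a holomorphic vector field on $Y$ which annihilates the equations, so its flow preserves every branch of our curve. It therefore lifts to a holomorphic section of $T_\Cc\otimes\mathcal L$, which vanishes wherever the equations are not transverse. This section has $2-2g(\Cc)+\deg\mathcal L|_\Cc$ zeros. This bounds both the genus and the number of zeros. Take for $\Sigma$ the zeros, the points at infinity and the poles of the $z_q$.
\end{proof}

\section{Inverse branches}

We prove Proposition \ref{lower} for (C1) and (C2), and prepare the case (C3). We drop the index $n$ from $\Cc_n,\Sigma_n,N_n$ and extract subsequences when needed. We use the area--diameter lemma \cite{BD}, \cite[Lemma 3.6]{Di}: if a holomorphic disc in a compact K\"ahler manifold has small area $A$, then the half disc has diameter $O(\sqrt A)$.

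Let $y$ be either a marked point $b$, or the function $x_m$ with $m\to\infty$ and $n-m\to\infty$. Put $u:=(\lambda,y):\Cc\to\overline\Lambda\times\P^1$. Fix $j\geq1$ and put $s:=n-j$. By \eqref{height} and (H1), $\deg x_s=O(d^sN)$, while $u$ has area $o(d^sN)$. Let $\nu$ be a limit of the measures $(d^sN)^{-1}u_*(x_s^*\omega)$.

\begin{lemma}\label{prod}
The measures $(d^sN)^{-1}(u,x_s)_*(x_s^*\omega)$ tend to $\nu\otimes\omega$. On $\Lambda\times\P^1$, the measure $\nu$ projects to $S\wedge T_a$. Its conditional measures are $\delta_{b(\lambda)}$ if $y=b$, and $\mu_\lambda$ if $y=x_m$. In particular, this part of $\nu$ does not depend on $j$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function and $\gamma$ a smooth $1$-form on $\P^1$. By Stokes and Cauchy--Schwarz, $\int\chi(u)\,x_s^*d\gamma$ is $O\big((\mathrm{area}(u)\deg x_s)^{1/2}\big)=o(d^sN)$. This gives the first assertion. The second follows from (H1) and \eqref{act}.

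Suppose $y=x_m$. Put $g_q:=d^{-q}\log\|F_\lambda^q(Z)\|-\log\|Z\|$. These functions converge locally uniformly on $\Lambda\times\P^1$ to a function $g$ with $\mu_\lambda=\omega+\ddc_zg$. For a test function $\chi$,
$$d^{-s}\int\chi(u)\,x_s^*\omega=d^{-m}\int\chi(u)\,x_m^*\omega+d^{-m}\int g_{s-m}(u)\,u^*\ddc\chi .$$
The terms of $u^*\ddc\chi$ which involve $d\lambda$ or $d\bar\lambda$ have mass $o(d^mN)$. The proof of the first assertion also shows that $(d^mN)^{-1}(\lambda,x_m)_*(x_m^*\omega)$ tends to $(S\wedge T_a)\otimes\omega$ over $\Lambda$. So, after division by $N$, the right side tends to the integral of $\langle\mu_\lambda,\chi(\lambda,\cdot)\rangle$ against $S\wedge T_a$.
\end{proof}

For small $r>0$, choose finitely many points of $\P^1$, indexed by $\alpha$. Rotate each to the origin, and let $D_\alpha(r')$ be the disc of radius $r'$ in the resulting coordinate. We arrange that the $D_\alpha(r/2)$ cover $\P^1$, and that each point lies in at most $K$ of the $D_\alpha(8r)$, with $K$ an absolute constant.

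A \emph{branch over $\alpha$} is a component $\Delta$ of $x_s^{-1}(D_\alpha(8r))$ on which $x_s$ is bijective. We use $t=x_s$ as a coordinate on it and write $f_t$ for $f_{\lambda(t)}$.

\begin{proposition}\label{branches}
There is $C_0$, independent of $r,l,j$, with the following property. For $r$ small, $l\geq l(r)$ and any $j$, there are sets $\Bc_\alpha$ of branches over $\alpha$ such that, along a subsequence:
\begin{enumerate}
\item The branches in $\Bc_\alpha$ avoid $\Sigma$. On them, the diameter of $u(D_\alpha(4r))$ tends to $0$ uniformly.
\item On each of them there is a holomorphic map $\varphi:D_\alpha(4r)\times D_\alpha(2r)\to\P^1$ with $f_t^{s-l}(\varphi(t,z))=z$ and $\varphi(t,t)=x_l(t)$.
\item The measures $(d^sN)^{-1}\sum_{\Delta\in\Bc_\alpha}\delta_{u(0)}$ tend to $(1-\kappa_\alpha)\nu$, where $0\leq\kappa_\alpha\leq1$ and $\int\sum_\alpha\kappa_\alpha\,d\nu\leq C_0$.
\end{enumerate}
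\end{proposition}

We first use this proposition. A \emph{target} is a triple $(Q,\beta,\alpha)$, where $Q\subset\Lambda\times\P^1$ is open and $\beta:Q\to D_\alpha(r)$ is holomorphic with $f_\lambda^j(\beta(\lambda,y))=y$. Let $\Delta\in\Bc_\alpha$ satisfy $u(D_\alpha(4r))\subset Q$. The map $t\mapsto\beta(u(t))$ sends $D_\alpha(4r)$ into $D_\alpha(r)$, so it has a unique fixed point, and this point is attracting. Since $f_\lambda^j$ is locally injective at $\beta$, it is a simple solution of $x_n=y$. We say that the target \emph{selects} it.

\begin{lemma}\label{count}
Assume that $y$ is not exceptional for $f_\lambda$, for $\nu$-almost every $(\lambda,y)\in\Lambda\times\P^1$. Let $\epsilon>0$ and $0\leq\theta\leq1$. Take $r$ small enough and $l\geq l(r)$.

Suppose that for each $j$ we are given a collection of targets with the following property. For $\nu$-almost every $(\lambda,y)$ and all $j$ large enough, at least $(\theta-\epsilon)d^j$ distinct points of $f_\lambda^{-j}(y)$ are values at $(\lambda,y)$ of targets of the collection.

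Count the selected points by a measure on $\Lambda$, divided by $d^nN$. Then, for $j$ large, its limit values $\nu'$ satisfy $\|(\theta\,S\wedge T_a-\nu')^+\|\leq C_1\epsilon$, with $C_1$ independent of $\epsilon$.
\end{lemma}

\begin{proof}
We work on $\Lambda\times\P^1$, and let $\nu''$ be the limit obtained by pushing the selected points forward by $u$. Let $X_r$ be the set where $\mu_\lambda(\overline{D_\alpha(r)})<\epsilon$ for all $\alpha$. The $\mu_\lambda$ have no atoms, so for $r$ small the complement of $X_r$ has $\nu$-measure less than $\epsilon$.

Let $U_j$ be the union of the open sets $Q$ on which the collection provides at least $(\theta-\epsilon)d^j$ maps $\beta$, distinct at every point, with at most $\epsilon d^j$ of them for each $\alpha$. By hypothesis and \eqref{lyu}, almost every point of $X_r$ lies in $U_j$ for all large $j$. So for $j$ large the complement of $U_j$ has measure less than $2\epsilon$.

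On such a set $Q$, different maps $\beta$, or different branches over the same $\alpha$, select different points. By (1) and (3) of Proposition \ref{branches}, we have on $Q$, and hence on $U_j$,
$$\nu''\geq d^{-j}\sum_\beta(1-\kappa_{\alpha(\beta)})\,\nu\geq\Big(\theta-\epsilon-\epsilon\sum_\alpha\kappa_\alpha\Big)\nu .$$
Thus $\|(\theta\nu-\nu'')^+\|\leq(\|S\wedge T_a\|+C_0+2)\epsilon$. Project to $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower} for (C1) and (C2)]
Take $y=b$ or $y=x_m$. For $\nu$-almost every $(\lambda,y)$, the point $y$ is not postcritical. In the first case this holds because $S\wedge T_a$-almost every parameter is very general. In the second it holds because $\mu_\lambda$ has no atoms. Such a point has $d^j$ simple preimages, and each of them is the value of a target. Apply Lemma \ref{count} with $\theta=1$ and all targets, and let $\epsilon\to0$.
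\end{proof}

\begin{proof}[Proof of Proposition \ref{branches}]
By Riemann--Hurwitz, a component of degree $e\geq2$ over a disc contains at least $e-1\geq e/2$ ramification points, counted with multiplicity. So there are at least $\deg x_s-2\,\mathrm{ram}_\alpha$ branches over $\alpha$, where $\mathrm{ram}_\alpha$ is the number of ramification points over $D_\alpha(8r)$; compare \cite[Lemma 3.4]{Di}. By (H2),
$$\sum_\alpha\mathrm{ram}_\alpha\leq K(2\deg x_s+2g(\Cc))=O(d^sN).$$
We now discard three kinds of branches. Each point of $\Cc$ lies in at most $K$ branches.

(a) Discard those which meet $\Sigma$, and those on which $u$ has area larger than $\eta_n$. If $\eta_n\to0$ slowly enough, there are $o(d^sN)$ of them. The area--diameter lemma gives (1).

(b) Discard those containing a point where $x_q=f_\lambda(c)$, for some critical point $c$ and some $q$ with $l<q\leq s$. On the components of $\Cc$ where none of these equations holds identically, there are $O(\sum_{q\leq s}d^qN)=O(d^sN)$ such points. On any other component $\Cc'$, \eqref{height} gives $\deg x_s\leq Cd^{s-l}\deg\Cc'$. If $l$ is large in terms of the number of discs, these components carry at most $d^sN$ branches in all.

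(c) Put
$$A(\Delta):=\sum_{q=l}^{s-1}2^{q/2}\sum_c\int_\Delta(f_\lambda^{s-q}(c))^*\omega .$$
By \eqref{height}, $\sum_\Delta A(\Delta)=O(2^{-l/2}d^sN)$. Discard the $O(d^sN)$ branches with $A(\Delta)>2^{-l/4}$.

Let $\Bc_\alpha$ be the set of remaining branches. All the constants above are independent of $r,l,j$. Hence
$$\sum_\alpha(\deg x_s-\#\Bc_\alpha)\leq(C_0+o(1))d^sN.$$
Let $\nu_\alpha$ be a limit of the measures in (3). The branches over $\alpha$ are disjoint. So (1) and Lemma \ref{prod} give $\nu_\alpha\otimes\omega\leq\nu\otimes\omega$ over $D_\alpha(4r)$, that is, $\nu_\alpha\leq\nu$. Comparing total masses gives (3).

It remains to prove (2). Fix $\Delta\in\Bc_\alpha$ and drop the index $\alpha$. By (c) and the area--diameter lemma, each function $f_t^{s-q}(c)$ with $l\leq q<s$ varies by at most $\epsilon_q:=C2^{-l/8-q/4}$ on $D(4r)$. We use this only when it takes a value in $D(3r)$, and we measure it in the coordinate of that disc. For $l$ large, $\sum_{q\geq l}\epsilon_q<r$. Put $r_s:=3r$ and $r_q:=r_{q+1}-\epsilon_q$, so that $r_l>2r$.

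We construct, by descending induction on $q$, holomorphic maps $\varphi_q$ on $D(4r)\times D(r_q)$ with
$$f_t^{s-q}(\varphi_q(t,z))=z,\qquad\varphi_q(t,t)=x_q(t).$$
Start with $\varphi_s(t,z)=z$. Suppose that $\varphi_{q+1}$ is constructed, and that $\varphi_{q+1}(t_0,z_0)=f_{t_0}(c)$ for some critical point $c$ and some $z_0\in D(r_q)$. Put $v(t):=f_t^{s-q}(c)$. Then $v(t_0)=z_0$, so $v$ maps $D(4r)$ into $D(r_{q+1})$.

The set of $t$ where $\varphi_{q+1}(t,v(t))=f_t(c)$ is closed and non-empty. It is also open, by uniqueness of the local inverse of $f_t^{s-q-1}$. So it is all of $D(4r)$. But $v$ has a fixed point $t_1$, and there
$$x_{q+1}(t_1)=\varphi_{q+1}(t_1,t_1)=f_{t_1}(c).$$
This contradicts (b).

Therefore $\varphi_{q+1}$ avoids the critical values on the simply connected set $D(4r)\times D(r_q)$, and it lifts through $f_t$. Let $\varphi_q$ be the lift with $\varphi_q(0,0)=x_q(0)$. Uniqueness of lifts gives $\varphi_q(t,t)=x_q(t)$. Finally, take $\varphi:=\varphi_l$.
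\end{proof}

\section{Distribution of cycles with given multiplier}

We prove Proposition \ref{lower} for (C3). Fix $R>\sup|w|$. We apply the previous section with $a=b=c$, where $c$ is an active critical point.

Call a point of $f_\lambda^{-j}(c)$ \emph{regular} if it is not a critical point of $f_\lambda^j$. At a very general parameter, the number of regular points is $\theta(c)d^j$ for all large $j$, where $\theta(c)$ is computed in the next proof.

\begin{lemma}\label{sum}
We have $\sum_c(E(c)-1)\theta(c)T_c=T_\bif$, where the sum is over the active critical points.
\end{lemma}

\begin{proof}
Let $c^+$ be the first critical point in the forward orbit of $c$ at a very general parameter, and let $q(c)\geq1$ be the time at which it is reached. Put $E(c^+):=1$ if there is no such point. Then $E(c)=e(c)E(c^+)$. If $c^+$ exists, then $T_{c^+}=d^{q(c)}T_c$.

Sort the non-regular preimages of $c$ according to the last critical point through which they pass. This gives
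$$\theta(c)=1-\sum_{c_1:\ c_1^+=c}e(c_1)\,d^{-q(c_1)} .$$
The sum in the statement is therefore
$$\sum_c\big[E(c)-1-e(c)(E(c^+)-1)\big]T_c=\sum_c(e(c)-1)T_c .\qedhere$$
\end{proof}

Let $\mathcal P\subset(\Cc\setminus\Sigma)\times\P^1$ be the scheme $f_t^n(z)=z$, and $\rho$ the multiplier function on it. We call $t_0\in\Cc\setminus\Sigma$ a \emph{centre for $c$} if the following hold.
\begin{enumerate}
\item At $t_0$, the point $c$ has exact period $n$. Its cycle contains no critical points other than those which its orbit meets at very general parameters.
\item The component $W$ of $\{|\rho|<R\}$ in $\mathcal P$ which contains $(t_0,c)$ is a smooth reduced disc. The map $\rho:W\to\{|\rho|<R\}$ is equivalent to $\zeta\mapsto\zeta^{E(c)-1}$.
\end{enumerate}

\begin{lemma}\label{window}
Let $\lambda_0$ be very general. Fix $r$ and $l\geq l(r)$ such that $f_{\lambda_0}^q(c)$ is not critical for $q\geq l$. Let $B$ be a disc centred at $c(\lambda_0)$. There are $\eta>0$ and a neighbourhood $Q_0$ of $\lambda_0$, independent of $j$ and $n$, with the following property.

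Let $(\beta_\lambda)_{\lambda\in Q}$, with $Q\subset Q_0$, be a holomorphic family of inverse branches of $f_\lambda^j$ on $B$, whose images lie in $D_\alpha(r)$ and have diameter at most $\eta$. Then, for $n>j+l$, every point selected by the target $(Q\times B,\beta,\alpha)$ is a centre for $c$, and $W$ lies over the disc $D_\alpha(4r)$ of its branch.
\end{lemma}

\begin{proof}
Put $E:=E(c)$. Use a local coordinate $\zeta$ vanishing at $c(\lambda)$, and a local coordinate near $x_l(\lambda_0)$. For $Q_0$ and $r_1$ small, the disc $|\zeta|<2r_1$ lies in $B$, and on it
$$f_\lambda^l(\zeta)=x_l(\lambda)+A(\lambda,\zeta)\zeta^E,$$
with $|A|$ bounded above and below. We may also assume that, on $Q_0$, the orbit of $c$ up to time $l$ meets the same critical points, at the same times, as it does at $\lambda_0$.

Fix the branch $\Delta$ which carries the selected point $t_0$. For $|\tau|<2r_1$, the equation $t=\beta_{\lambda(t)}(\tau)$ has a unique solution $t(\tau)\in D_\alpha(4r)$. It is holomorphic and injective in $\tau$, because $\tau$ is the $\zeta$-coordinate of $x_n(t)$. So $\tau$ is a coordinate on $\Cc$, vanishing at $t_0$. With $\varphi$ as in Proposition \ref{branches}, put
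$$\Phi(\tau,\zeta):=\varphi\big(t(\tau),\beta_{\lambda(t(\tau))}(\zeta)\big).$$
For fixed $\tau$ this is an inverse branch of $f_t^{n-l}$, and $\Phi(\tau,\tau)=x_l$. In particular, $f_{t_0}^{n-l}$ is not critical at $x_l$. So the cycle of $c$ at $t_0$ meets critical points only before time $l$, as it does at $\lambda_0$. Since $c$ is not periodic at $\lambda_0$, its exact period at $t_0$ is $n$. This proves (1).

The map $\varphi(t,\cdot)$ is injective, and its image has $\mu_{\lambda(t)}$-measure at most $d^{l-s}\leq1/2$. The measures $\mu_\lambda$ vary continuously and have no atoms. So, for $Q_0$ small, this image omits two points whose distance is bounded below. Injective holomorphic maps with this property form a normal family. Hence the diameter of the image of $\Phi(\tau,\cdot)$ tends to $0$ with $\eta$, uniformly. We can write
$$\Phi(\tau,\zeta)-\Phi(\tau,\tau)=(\zeta-\tau)\Psi(\tau,\zeta).$$
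The function $\Psi$ has no zeros. By the maximum principle, it tends to $0$ with $\eta$, uniformly on the bidisc $|\tau|,|\zeta|<r_1$.

Put $\Theta:=\Psi/A$. In this bidisc, the equation $f_t^l(\zeta)=\Phi(\tau,\zeta)$ defines an open subset of $\mathcal P$. The equation and the multiplier are
$$\zeta^E=(\zeta-\tau)\Theta(\tau,\zeta),\qquad\rho=\frac{\partial_\zeta(A\zeta^E)}{\partial_\zeta\Phi}.$$
Choose $\sigma$ with $\sigma^{E-1}=\Theta(0,0)$, and put $\tau=\sigma\tau'$, $\zeta=\sigma\zeta'$. Below, $o(1)$ refers to $\eta\to0$ and is uniform for $(\tau',\zeta')$ bounded.

Since $0<|\Theta|<1$, the Borel--Carath\'eodory inequality gives
$$\log\frac{\Theta(\sigma\tau',\sigma\zeta')}{\Theta(0,0)}=O\big(|\sigma|\log|\sigma|^{-1}\big)=o(1).$$
Also $A=A(0,0)(1+o(1))$. Using Cauchy's estimates in the new variables, the equation and the multiplier become
$$\tau'=\zeta'-\zeta'^E(1+o(1)),\qquad\rho=\zeta'^{E-1}(E+o(1)).$$
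So, over any fixed disc $|\zeta'|<R_1$ and for $\eta$ small, the equation defines a smooth graph $\tau'=\tau'(\zeta')$. On this graph, $\rho$ is the $(E-1)$-th power of a function which vanishes at $0$ and is close to $E^{1/(E-1)}\zeta'$. Taking $R_1$ large in terms of $R$ gives (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower} for (C3)]
Fix $\epsilon>0$ and an active critical point $c$. It is not exceptional at very general parameters. Choose $r$ as in Lemma \ref{count}, and $l$ as in Lemma \ref{window}.

Let $\lambda_0$ be very general, and fix $j_0$ large. On a small disc $B'$ centred at $c(\lambda_0)$, the $\theta(c)d^{j_0}$ regular points define inverse branches of $f_{\lambda_0}^{j_0}$. At each further step the images of the branches are disjoint, so at most $2d-2$ of them contain a critical value. Hence, for $j\geq j_0$, the map $f_{\lambda_0}^j$ has at least
$$\Big(\theta(c)-(2d-2)\sum_{q\geq j_0}d^{-q}\Big)d^j\geq(\theta(c)-\epsilon/2)d^j$$
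inverse branches on $B'$.

Let $B$ be the half disc, and let $\eta$ be given by Lemma \ref{window}; we may take $\eta<r/10$. Since the images are disjoint, the area--diameter lemma shows that all but a bounded number of the branches send $B$ to a set of diameter less than $\eta$. These branches persist on $B$ for $\lambda$ near $\lambda_0$. So, for $j$ large, at least $(\theta(c)-\epsilon)d^j$ distinct preimages of $c(\lambda_0)$ are values of targets to which Lemma \ref{window} applies.

Let the collection consist of all these targets, for all very general $\lambda_0$. By Lemma \ref{count}, the selected points, counted and divided by $d^nN$, have limit values at least $\theta(c)\,S\wedge T_c$, up to an error of mass $C_1\epsilon$. They are centres for $c$. By (1) of Proposition \ref{branches}, the images in $\Lambda$ of their discs $W$ have diameter tending to $0$.

The map $(t,z)\mapsto(t,f_t(z))$ is an automorphism of $\mathcal P$ which preserves $\rho$. It carries $W$ to $n$ components of $\{|\rho|<R\}$, each containing a single zero of $\rho$. These zeros are distinct, because $c$ has exact period $n$ at $t_0$.

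Components coming from different pairs $(t_0,c)$ are also distinct. Otherwise two different active critical points would lie on the same cycle at a centre for both. By (1), each would then belong to the orbit of the other at very general parameters. They would be periodic for all $\lambda$, hence not active.

Each component contains $E(c)-1$ transverse solutions of $\rho=w$. This uses $w\neq0$ when $E(c)>2$. After division by $n$, each centre for $c$ thus contributes $E(c)-1$ to $\sigma_n$. Sum over $c$ and let $\epsilon\to0$. By Lemma \ref{sum}, the lower bound is
$$\sum_c(E(c)-1)\theta(c)\,S\wedge T_c=S\wedge T_\bif .$$
This completes the proof of Proposition \ref{lower}, and of Theorem \ref{main}.
\end{proof}

\end{document}
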